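\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{assumption}[proposition]{Assumption}
\newtheorem{remark}[proposition]{Remark}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\hbar}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\numberwithin{equation}{section}

\begin{document}
\title[Spectral determinants of the $Y^{N,0}$ mirror curves]{The spectral determinants of the $Y^{N,0}$ mirror curves\\ and the Codesido--Grassi--Mari\~no conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

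\begin{abstract}
We consider the operator obtained by quantizing the mirror curve of the toric Calabi--Yau threefold $Y^{N,0}$, a curve of genus $N-1$. A conjecture of Codesido, Grassi and Mari\~no expresses its generalized spectral determinant exactly in terms of topological string free energies. We prove the conjecture for this family in every genus, for every positive mass and every $\h>0$. More precisely, we show that: (i) the grand potential converges at large radius, locally uniformly in $\h>0$, (ii) for Diophantine $\h/\pi$ and small mass, the resolvent can be built from the double sine function and two modular dual series, and (iii) the resulting trace formula integrates to the conjectured expression.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The mirror of a toric Calabi--Yau threefold is encoded in a curve in $\C^\times\times\C^\times$, and quantization turns this curve into a difference operator on $L^2(\R)$. For curves of genus one, Grassi, Hatsuda and Mari\~no conjectured an exact formula for the spectral determinant of this operator \cite{GHM}. For curves of genus $g\geq2$ there are $g$ spectral parameters $\kappa_j=e^{\mu_j}$, which multiply noncommuting trace class operators. Codesido, Grassi and Mari\~no \cite{CGM} introduced a generalized spectral determinant $\Xi(\kappa_1,\dots,\kappa_g)$ and conjectured that
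\begin{equation}\label{conj}
\Xi(\kappa)=\sum_{n\in\Z^g}\exp\big(A+J(\mu+2\pi i n)\big).
\end{equation}
Here $A$ is independent of $\kappa$. The grand potential $J$ combines the Nekrasov--Shatashvili (NS) free energy at $q=e^{i\h}$ with the Gopakumar--Vafa (GV) free energy at $\tilde q=e^{4\pi^2i/\h}$. Each of these has a dense set of poles on the line $\h>0$, so the convergence of the right-hand side is part of the problem.

In this article, we prove \eqref{conj} for the threefolds $Y^{N,0}$, which engineer five-dimensional $SU(N)$ gauge theory. Their mirror curves are the spectral curves of the periodic relativistic Toda lattice,
\begin{equation}\label{curve}
\Lambda(e^{\mathsf p}+e^{-\mathsf p})+t(y)=0,\qquad t(y)=\sum_{j=0}^N\kappa_je^{(N/2-j)y},\qquad\kappa_0=\kappa_N=1,
\end{equation}
and have genus $N-1$. The main result is Theorem \ref{mainthm}. It holds for all $\Lambda>0$ and all $\h>0$, including rational multiples of $\pi$. Our concern is the higher genus case $N\geq3$, although $N=2$ need not be excluded.

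In the first part of the paper (Sections \ref{defsec}--\ref{convsec}), we define the two sides of \eqref{conj} and show that the right-hand side converges and is continuous in $\h$ (Theorem \ref{convthm}). The point is that the blowup equations control second differences of the free energy without any small divisors.

In the second part (Sections \ref{solsec}--\ref{sumsec}), we compute the left-hand side for Diophantine $\h/\pi$. We solve the difference equation attached to \eqref{curve} by products of double sine functions, corrected by a $q$-series. These solutions have poles which fill $N$ vertical lines densely. A dual $\tilde q$-series removes all the poles and produces the resolvent. In the trace of the resolvent, the double sine functions give the classical and one-loop terms of $J$, the $q$-series gives the NS term, and the $\tilde q$-series gives the GV term together with the sum over $n$.

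\subsection{Relation to earlier work}
Our setting resembles the treatment of modular dual pairs of difference equations by Lenells and Roussillon \cite{LR}, which builds on Ruijsenaars \cite{R}. There, eigenfunctions for $|q|=1$ are made from the double sine function and from contours separating ascending and descending poles. Identities follow by shifting these contours, and $q$-series appear as sums of residues. We use the same double sine function, and a similar contour appears in the proof of our trace formula.

Trace class properties of quantized mirror curves were proved in \cite{KM,LST}. Formula \eqref{conj} was worked out and tested for $Y^{N,0}$ in \cite{BGT2}. A four-dimensional scaling limit of it was treated by isomonodromic methods in \cite{BGT1} for $N=2$ and in \cite{GGH} for general $N$. For the relation to $q$-Painlev\'e equations, see \cite{BGT3,BS}. We know of no earlier proof of \eqref{conj} at finite $\h$ for a curve of genus at least two.

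Several ingredients are adapted from other work. Entire solutions made of modular dual factors appear in \cite{KS,BKP,FG}, and the shape of the resolvent kernel is that of \cite{FT}. Lemma \ref{varlemma} is an instance of the theory of discrete integrable operators \cite{IIKS,B}, and the sum over charged partitions is that of \cite{NO}. The integral equation for the NS free energy is due to \cite{NS,MY,Bou}, and its relation to the Baxter equation to \cite{KT}. The cancellation of poles in $J$ was found in \cite{HMMO}; see \cite{HO} for integral representations. Blowup equations were first brought into this subject in \cite{GG}.

\subsection{Organization of the paper}
Section \ref{defsec} contains the definitions, and Section \ref{convsec} the convergence proof. Solutions of the difference equation are constructed in Section \ref{solsec}. The trace formula is derived in Section \ref{tracesec}, and the conjecture is proved in Section \ref{sumsec}. Section \ref{conclsec} lists some open questions. Appendix \ref{appA} deals with the double sine function and Appendix \ref{appB} with the NS limit.

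\section{The spectral determinant and the grand potential}\label{defsec}

Throughout, $N\geq2$, $\h>0$, and $C,c$ denote positive constants which may change from line to line. We write
\[
\Lambda=e^{-\xi/2},\qquad z=e^{-\xi},\qquad\tilde z=e^{-2\pi\xi/\h},\qquad[x]=2\sinh\tfrac x2,\qquad\langle y\rangle=2\sinh\tfrac{\pi y}\h .
\]
Unless stated otherwise, $\xi$ is real and $a=(a_1,\dots,a_N)$ satisfies $\sum a_\alpha=0$. We put $a_{\alpha\beta}=a_\alpha-a_\beta$ and let $\mathsf Q=\{n\in\Z^N:\sum n_\alpha=0\}$ be the root lattice.

\subsection{The spectral determinant}
Let $\mathsf p=-i\h\partial_y$. The quantization of \eqref{curve} is $H=H_0+V$, where
\[
H_0=2\Lambda\cosh\mathsf p+2\cosh\tfrac{Ny}2,\qquad V=\sum_{j=1}^{N-1}\kappa_je^{(N/2-j)y}.
\]
The sums are form sums on the intersection $\mathcal H$ of the form domains of the two terms of $H_0$. The generalized spectral determinant is
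\begin{equation}\label{Xidef}
\Xi(\kappa)=\det\big(1+H_0^{-1/2}VH_0^{-1/2}\big).
\end{equation}
In \cite{CGM} the curve is first divided by one of the monomials of $V$. This only conjugates $H_0^{-1}V$.

\begin{lemma}\label{Xilemma}
The determinant \eqref{Xidef} is well defined. It is entire in $\kappa$, real-analytic in $\xi$, and continuous from the left in $\h$.
\end{lemma}
\begin{proof}
Let $\omega^2=(2\cosh\frac{Ny}2)^{1-2/N}$, so that $V/\omega^2$ is bounded. Operator monotonicity gives $\omega^2\leq H_0^{1-2/N}$, and hence $H_0^{-1/2}\omega^2H_0^{-1/2}\leq H_0^{-2/N}$. Since $H_0\geq c_k(\mathsf p^{2k}+y^{2k})$ for every $k$, the eigenvalues of $H_0$ grow faster than any power. Thus $\omega H_0^{-1/2}$ is Hilbert--Schmidt, and $\Xi=\det(1+\omega^{-2}V\mathsf K)$ with the trace class operator $\mathsf K=\omega H_0^{-1}\omega$.

Changing $\Lambda$ to $\Lambda'$ replaces $H_0$ by $H_0^{1/2}(1+(\Lambda'-\Lambda)\mathsf B)H_0^{1/2}$ with $\mathsf B$ bounded, which gives the analyticity. If $\h_k\uparrow\h$, the forms of $H_0$ increase to their limit. By the monotone convergence theorem for forms, the operators $\mathsf K$ decrease weakly to their limit, and therefore converge in trace norm.
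\end{proof}

\subsection{The quantum mirror map}
Let $\kappa_j=e^{\mu_j}$, $\mu_0=\mu_N=0$, and define the large radius domain
\[
\mathcal D_R=\{\mu\in\C^{N-1}:\re(2\mu_j-\mu_{j-1}-\mu_{j+1})>R,\ 1\leq j\leq N-1\}.
\]
On the line $\re y=y_j:=\frac12\re(\mu_{j+1}-\mu_{j-1})$, the monomial $m_j=\kappa_je^{(N/2-j)y}$ satisfies $|m_j|\geq e^{R/2}$ and $t/m_j=1+O(e^{-R/2})$. If $z$ is bounded and $R$ is large, the contraction principle gives a unique solution of
\begin{equation}\label{riccati}
X(y)=t(y)-\frac z{X(y-i\h)}
\end{equation}
on this line with $|X/m_j-1|\leq\frac12$. The quantum mirror map \cite{ACDKV} is the map $\mu\mapsto a(\mu)$ defined by
\begin{equation}\label{mirror}
a_1+\dots+a_j=\mu_j+\frac1{2\pi}\int_0^{2\pi}\log\frac X{m_j}(y_j+i\theta)\,d\theta .
\end{equation}
It is holomorphic in $(\mu,\xi)$ and continuous in $\h$, and $a_\alpha=\mu_\alpha-\mu_{\alpha-1}+O(e^{-R/2})$. It maps $\mu+2\pi i\Z^{N-1}$ bijectively onto $a(\mu)+2\pi i\mathsf Q$.

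\subsection{The grand potential}
The refined partition function of $Y^{N,0}$, with the fibre classes removed, is Nekrasov's sum over $N$-tuples of partitions,
\begin{equation}\label{Zdef}
Z(\ve_1,\ve_2,a;z)=\sum_{\lambda^1,\dots,\lambda^N}z^{|\lambda|}\prod_{\alpha,\beta=1}^N\prod_{(i,j)\in\lambda^\alpha}\frac1{[x][\ve_1+\ve_2-x]},
\end{equation}
where $x=a_{\beta\alpha}+(i-(\lambda^\beta)'_j)\ve_1+(\lambda^\alpha_i-j+1)\ve_2$. This is the function $Z^{\rm inst}$ of \cite{NY2}. The limit
\[
W(a)=\lim_{\ve_2\to0}\ve_2\log Z(i\h,\ve_2,a;z)
\]
exists coefficientwise in $z$ (Lemma \ref{NSlemma}), and $iW$ is the instanton part of the NS free energy. We expand $W$ and $\log Z$ in the monomials $e^{-T_d}$, where
\[
T_d=d_0\xi+\sum_{\alpha=1}^{N-1}d_\alpha a_{\alpha,\alpha+1},\qquad d\in\Z_{\geq0}^N,\qquad|d|=d_0+\dots+d_{N-1}.
\]
Every box in \eqref{Zdef} contributes at least one factor $e^{-a_{\alpha,\alpha+1}}$, so only classes with $1\leq d_0\leq|d|/2$ occur. Introduce the Euler operator
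\[
E=\sum_\alpha a_\alpha\partial_{a_\alpha}+\xi\partial_\xi+\h\partial_\h .
\]

Let $\gamma_0(x)=\frac12\cot\frac x2$ and $\gamma_1(x)=(2\sin\frac x2)^{-1}$. For $\epsilon\in\{0,1\}$ and $\re T>0$, define
\begin{equation}\label{chidef}
\chi_\epsilon(T)=\frac1{2\pi i}\oint\frac{\pi\gamma_\epsilon(\h s)\,e^{-sT}}{2s\sin^2\pi s}\,ds,
\end{equation}
where the contour is the positively oriented boundary of a half-strip $\re s>s_0:=\frac12\min(1,2\pi/\h)$, $|\im s|<\eta$. The choice $\eta=(1+|\im T|)^{-1}$ gives
\begin{equation}\label{chibound}
|\chi_\epsilon(T)|\leq C(1+|\im T|)^2e^{-s_0\re T},\qquad\re T\geq1,
\end{equation}
locally uniformly in $\h$.

\begin{assumption}[Restriction on $\h$]\label{dioph}
There are $c,\nu>0$ such that $|\h n+\pi m|\geq c(|n|+|m|)^{-\nu}$ for all $(n,m)\in\Z^2\setminus\{0\}$.
\end{assumption}

This holds for almost every $\h$, and it will be removed at the end. Under Assumption \ref{dioph}, the residue theorem gives
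\begin{equation}\label{chiseries}
\chi_\epsilon(T)=\sum_{k\geq1}\frac{(-1)^{k\epsilon}e^{-2\pi kT/\h}}{k(1-\tilde q^k)(1-\tilde q^{-k})}+\frac1{2\pi}(T\partial_T+\h\partial_\h-1)\sum_{k\geq1}\frac{\gamma_\epsilon(k\h)}{k^2}e^{-kT}.
\end{equation}
The grand potential of $Y^{N,0}$, written as a function of $a$, is
\begin{equation}\label{Jdef}
J(a)=J_0(a)+\frac i{2\pi}(E-1)W(a)+\log Z\Big(\frac{4\pi^2i}\h,-\frac{4\pi^2i}\h,\frac{2\pi a}\h;(-1)^N\tilde z\Big),
\end{equation}
where
\begin{equation}\label{J0def}
J_0(a)=\frac\xi{4\pi\h}\sum_\alpha a_\alpha^2+\sum_{\alpha<\beta}\mathsf j(a_{\alpha\beta}),\qquad\mathsf j(x)=\frac{x^3}{12\pi\h}+\Big(\frac\pi{6\h}-\frac\h{24\pi}\Big)x-2\chi_0(x).
\end{equation}
To compare with \cite{CGM}, note that $(E-1)F=\sum_iT_i\partial_{T_i}F+\h^2\partial_\h(F/\h)$ in terms of the K\"ahler parameters $T_i$. The sign $(-1)^N$ is the $B$-field. The term $-2\chi_0(a_{\alpha\beta})$ is the sum of the GV and NS contributions of a fibre class.

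\section{Convergence of the grand potential}\label{convsec}

In this section, we show that \eqref{Jdef} makes sense for every $\h>0$. Write
\[
\log Z(i\h,-i\h,a;z)=\sum_df_d(q)e^{-T_d},\qquad W=\sum_dw_d(\h)e^{-T_d}.
\]
A summand of \eqref{Zdef} has $2N|\lambda|$ factors, each involving a power of $q$ with exponent $O(|\lambda|)$. Hence $f_d$ and $w_d$ are rational functions of $q^{1/2}$ with poles of order $O(|d|^2)$ at $0$ and $\infty$. Their other poles lie at roots of unity.

We use two known results. The first is the GV form of the free energy: there are integers $\Omega_d$ and Laurent polynomials $\hat f_d$ such that
\begin{equation}\label{GV}
f_d(q)=\sum_{k\mid d}\frac{\Omega_{d/k}}{k(1-q^k)(1-q^{-k})}+\hat f_d(q).
\end{equation}
This is Konishi's theorem for the topological vertex \cite{K}, combined with the identification of the vertex partition function with \eqref{Zdef} at $\ve_1+\ve_2=0$ \cite{IK,EK,Zh}.

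The second is the system of blowup equations \cite[Eqs. (2.2), (2.3) and Theorem 2.4]{NY2}. Let $\mathsf P=\{k\in\R^N:\sum k_\alpha=0,\ k_{\alpha\beta}\in\Z\}$, let $\mathcal C\in\mathsf P/\mathsf Q$, and let $s\in\{-\frac N2,1-\frac N2,\dots,\frac N2\}$. If $\mathcal C=\mathsf Q$ or $s=\pm\frac N2$, then
\begin{equation}\label{blowup}
Z(\ve_1,\ve_2,a;z)=\sum_{k\in\mathcal C}A_{k,s}\,Z(\ve_1,\ve_2-\ve_1,a+\ve_1k;e^{s\ve_1}z)\,Z(\ve_1-\ve_2,\ve_2,a+\ve_2k;e^{s\ve_2}z).
\end{equation}
After extracting the large exponentials from the denominators in \cite{NY2}, the coefficients take the form
\begin{equation}\label{Aks}
A_{k,s}=\pm e^{*}z^{\frac12(|k|^2-\min_{k'\in\mathcal C}|k'|^2)}\prod_{\alpha<\beta}\Big(e^{-\frac12k_{\alpha\beta}(k_{\alpha\beta}-2s/N)a_{\alpha\beta}}\prod_{l=1}^{k_{\alpha\beta}^2}\frac1{1-e^{*}e^{-a_{\alpha\beta}}}\Big).
\end{equation}
Each $*$ stands for a real linear combination of $\ve_1$ and $\ve_2$, whose value we will not need.

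\begin{lemma}\label{boundlemma}
There is a constant $C$, depending only on $N$, such that for all irrational $\h/\pi$,
\begin{equation}\label{bounds}
|f_d|\,|q^{d_0}-1|^2\leq C^{|d|},\qquad\big|d_0w_d+f_dq^{Nd_0/2}(1-q^{-d_0})\big|\leq C^{|d|}.
\end{equation}
\end{lemma}
\begin{proof}
For $v=(k,s)$, let $v\cdot d=sd_0-\sum_\alpha d_\alpha k_{\alpha,\alpha+1}$. Divide \eqref{blowup} by its left-hand side, put $\ve_1=i\h$, and let $\ve_2\to0$. This gives
\begin{equation}\label{NSblowup}
\sum_{k\in\mathcal C}A_{k,s}\exp\Big(\sum_dF_d(k,s)e^{-T_d}\Big)=1,\qquad F_d(v):=f_dq^{v\cdot d}+(v\cdot d)w_d+i\partial_\h w_d .
\end{equation}
Let $\omega_1,\dots,\omega_{N-1}$ be the fundamental weights, $\omega_0=0$, $v_j=(\omega_j,\frac N2)$, and $\mathbf e=(0,1)$. Let $\mathcal V$ consist of the points $\pm v_j$ and $(0,s)$, and put $M_d=\max_{\mathcal V}|F_d|$.

We first claim that
\begin{equation}\label{quadratic}
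|F_d(k,s)|\leq C(1+|k|^2)M_d,\qquad k\in\mathsf P .
\end{equation}
The second difference of $F_d$ at $v_0,v_0-\mathbf e,v_0-2\mathbf e$ gives
\begin{equation}\label{second}
|f_d|\,|q^{d_0}-1|^2\leq4M_d .
\end{equation}
The combination $F_d(v_j)+F_d(-v_j)-F_d(v_0)-F_d(-v_0)$ gives
\[
|f_d|\,|q^{(v_j-v_0)\cdot d}-1|\,|q^{(v_j-v_0)\cdot d+Nd_0}-1|\leq4M_d .
\]
The last two factors differ by at most $N|q^{d_0}-1|$. Hence $|f_d||q^{u\cdot d}-1|^2\leq CM_d$ for every $u$ in the basis $\{-\mathbf e,v_1-v_0,\dots,v_{N-1}-v_0\}$ of $\mathsf P\times\Z$. Since $|q|=1$, all second differences of $F_d$ along this basis are bounded by $CM_d$ at every point. The value and the first differences at $v_0$ are bounded by $2M_d$. This proves \eqref{quadratic}.

Give $e^{-T_d}$ the degree $|d|$. Each $v\in\mathcal V$ labels a term in one of the equations \eqref{NSblowup}. By \eqref{Aks}, it is the only term of degree zero in that equation, and every other coefficient $A_{k,s}$ starts in degree at least $\max(1,c|k|^2)$. For a series $F$, let $\|F\|_D$ be the sum of the moduli of its coefficients of degree at most $D$, weighted by $\eta^{|d|}$, where $0<\eta<\frac12$. This seminorm is submultiplicative, and $\|A_v-1\|_D\leq C\eta$.

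Suppose that $\sum_{|d|<D}M_d\eta^{|d|}\leq1$. By \eqref{quadratic}, the other terms of the equation have total seminorm at most
\[
\sum_{k\in\mathsf P}\eta^{\max(1,c|k|^2)}\,2^{N|k|^2}e^{C(1+|k|^2)},
\]
which tends to $0$ with $\eta$. Solving for the term labelled by $v$ and taking the logarithm, we find that $\|\sum_dF_d(v)e^{-T_d}\|_D\leq1/|\mathcal V|$ if $\eta$ is small, independently of $D$ and $\h$. By induction, $M_d\leq\eta^{-|d|}$ for all $d$. The bounds \eqref{bounds} now follow from \eqref{second} and from the difference $F_d(v_0)-F_d(v_0-\mathbf e)$.
\end{proof}

\begin{theorem}[Convergence of the grand potential]\label{convthm}
Let $\xi_0\in\R$ and let $I\subset(0,\infty)$ be a compact interval. There is an $R$ such that the following holds for $\re\xi>\xi_0$ and $\re a_{\alpha,\alpha+1}>R$. If $\h\in I$ satisfies Assumption \ref{dioph}, then the series in \eqref{Jdef} converge absolutely. Their sum $J$ extends to a function which is continuous for all $\h\in I$ and holomorphic in $(a,\xi)$. The series
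\begin{equation}\label{XiTS}
\Xi^{\rm TS}(a)=\sum_{n\in\mathsf Q}e^{J(a+2\pi in)}
\end{equation}
converges locally uniformly in $(a,\xi,\h)$, and for real $\xi$ it does not vanish identically in $a$.
\end{theorem}
\begin{proof}
Letting $q\to1$ in \eqref{GV} and \eqref{bounds} gives $|\sum_{k\mid d}k^{-3}\Omega_{d/k}|\leq C^{|d|}$. By M\"obius inversion, $|\Omega_d|\leq C^{|d|}$. Let $\epsilon(d)\in\{0,1\}$ be the parity of $Nd_0$, and define $\hat w_d$ by
\[
iw_d=\sum_{k\mid d}\frac{\Omega_{d/k}}{k^2}\gamma_{\epsilon(d/k)}(k\h)+\hat w_d .
\]
By \eqref{bounds}, $iw_d$ has the same principal parts on the real $\h$-axis as $-if_dq^{Nd_0/2}(1-q^{-d_0})/d_0$. At $k\h=2\pi l$, the $k$th term of \eqref{GV} contributes
\[
\frac{(-1)^{l\epsilon(d/k)}\Omega_{d/k}}{k^2(k\h-2\pi l)},
\]
which is also the principal part of the $k$th term above. So $\hat w_d$ is a Laurent polynomial in $q^{1/2}$.

The Laurent polynomials $(q^{d_0}-1)^2\hat f_d$ and $(q^{d_0}-1)\hat w_d$ have degree $O(|d|^2)$ and are bounded by $C^{|d|}$ on the unit circle. Division by $q^{d_0}-1$ increases the largest coefficient by a factor $O(|d|^2)$. Therefore $\hat f_d$, $\hat w_d$ and $\partial_\h\hat w_d$ are bounded by $C^{|d|}$ on the unit circle.

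We have $\re T_d\geq\frac12(R-|\xi_0|)|d|$. Under Assumption \ref{dioph} the remaining denominators cost only powers of $|d|$, so the series in \eqref{Jdef} converge absolutely for large $R$. By \eqref{chiseries}, they can be rearranged as
\[
J=J_0+\sum_d\Big(\Omega_d\chi_{\epsilon(d)}(T_d)+(-1)^{Nd_0}\hat f_d(\tilde q)e^{-2\pi T_d/\h}+\frac1{2\pi}(E-1)\big(\hat w_de^{-T_d}\big)\Big).
\]
Every term is continuous in $\h$. By \eqref{chibound}, this series converges locally uniformly, and for large $R$ the function $J$ differs from the polynomial part of $J_0$ by at most $1+|\im a|^2+|\im\xi|^2$. At $a+2\pi in$, the real part of that polynomial is
\[
-\frac\pi\h\Big(|n|^2\re\xi+\sum_{\alpha<\beta}n_{\alpha\beta}^2\re a_{\alpha\beta}\Big)
\]
plus an affine function of $n$, which is constant if $a$ and $\xi$ are real. Hence \eqref{XiTS} converges. Its term $n=0$ dominates when $a$ is real and all $a_{\alpha,\alpha+1}$ are large.
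\end{proof}

\section{Solutions of the Baxter equation}\label{solsec}

In this section, we construct two pairs of solutions of
\begin{equation}\label{baxter}
\Lambda\big(\varphi(y+i\h)+\varphi(y-i\h)\big)=t(y)\varphi(y).
\end{equation}
The following assumption is in force until Theorem \ref{mainthm}.

\begin{assumption}[Restrictions on the parameters]\label{small}
Assumption \ref{dioph} holds. The vector $a$ is real and lies in a bounded open set on which all $a_{\alpha,\alpha+1}>R+1$, where $R$ is large enough for \eqref{mirror} and Theorem \ref{convthm}. The parameter $\xi$ is sufficiently large, depending on these data.
\end{assumption}

We let $\delta=\sum\delta a_\alpha\partial_{a_\alpha}$ be the derivative in a fixed real direction with $\sum\delta a_\alpha=0$. A prime denotes $\partial_y$, and
\[
\{f,g\}(y)=\Lambda\big(f(y+i\h)g(y)-f(y)g(y+i\h)\big).
\]
We will use the classical estimate of Hardy and Littlewood,
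\begin{equation}\label{HL}
|(q;q)_n|\geq C^{-n},\qquad|(\tilde q;\tilde q)_n|\geq C^{-n}.
\end{equation}
It holds because $\sum_nx^n/(q;q)_n=\exp\sum_kx^k/(k(1-q^k))$ converges for $|x|<1$ under Assumption \ref{dioph}, and likewise for $\tilde q$.

\subsection{Functions with dense poles}
Let $\mathcal P$ be the set of points
\[
p=y_{\alpha,n,r}=a_\alpha+i\h n+2\pi ir,\qquad n\in\Z,\quad r\in\Z+\tfrac12,
\]
and put $\|p\|=1+|n|+|r|$. Call a function $f$ \emph{admissible} if it is holomorphic off the lines $\re y=a_\alpha$ and if, in every disc, it is the sum of a holomorphic function and a series
\begin{equation}\label{adm}
\sum_{p\in\mathcal P}\sum_{j=1}^m\frac{f_{p,j}}{(y-p)^j}
\end{equation}
whose coefficients decay faster than any power of $\|p\|$.

\begin{lemma}\label{admlemma}
The admissible functions form an algebra which is stable under $\partial_y$ and under shifts by $\pm i\h$ and $\pm2\pi i$. An admissible function has an asymptotic Laurent expansion as $y\to p\in\mathcal P$ horizontally, with principal part given by \eqref{adm}. Each coefficient of this expansion is polynomially bounded in $\|p\|$ for $p$ in a bounded set. If all principal parts vanish, the function is entire. The residue theorem holds for rectangles with horizontal sides on $\R+i\h\Z$ and vertical sides off the lines $\re y=a_\alpha$.
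\end{lemma}
\begin{proof}
By Assumption \ref{dioph}, $|p-p'|\geq c(\|p\|+\|p'\|)^{-\nu}$ for $p\neq p'$. Hence the partial fraction coefficients of $(y-p)^{-j}(y-p')^{-k}$ are polynomially bounded, and products are admissible. The same bound shows that the terms of \eqref{adm} with poles other than $p$ converge uniformly, with all derivatives, on a short horizontal segment through $p$. This gives the expansions. Finally, $p$ has distance at least $c\|p\|^{-\nu}$ from a fixed line $\R+i\h k$, so \eqref{adm} converges uniformly on it and can be integrated termwise. The other assertions are immediate.
\end{proof}

We say that $f$ is \emph{regular} at $p$ if its principal part there vanishes. The series below have coefficients holomorphic in $a$ and can be differentiated termwise. So $\delta f$ is admissible, and it is regular at $p$ if $f$ is regular at $p$ for all $a$.

\subsection{First pair of solutions}
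Let $S$ be the double sine function of Appendix \ref{appA}. Define
\[
t_0(y)=\prod_\alpha2\cosh\frac{y-a_\alpha}2,\qquad\psi_\pm(y)=\Lambda^{\pm iy/\h}\prod_\alpha S\big(y-a_\alpha\mp\tfrac{i\h}2\big)^{\pm1},\qquad\varrho=\frac{\psi_-}{\psi_+}.
\]
By \eqref{Sshift}, we have $\Lambda\psi_\pm(y\pm i\h)=t_0(y)\psi_\pm(y)$, $\psi_+\psi_-=1/t_0$, and
\begin{equation}\label{rhoshift}
\frac{\varrho(y+i\h)}{\varrho(y)}=z\Theta(y):=\frac z{t_0(y)t_0(y+i\h)},\qquad\frac{\varrho(y+2\pi i)}{\varrho(y)}=\frac{\tilde z}{\prod_\alpha\langle y+i\pi-a_\alpha\rangle^2}.
\end{equation}
The zeros and poles of $\psi_\pm$ are simple and lie in $\mathcal P$. The zeros are the points with $\pm r>0$, $\pm n\geq1$, and the poles are those with $\pm r<0$, $\pm n\leq0$.

Abbreviate $y_{\alpha,n}=y_{\alpha,n,1/2}$. For $\pm n\geq1$, let $g_{\alpha,n}$ be the residue of $(\varrho(y+i\h n)/\varrho(y))^{\pm1}$ at its simple pole $y_{\alpha,0}$. It is a multiple of $z^{|n|}$, and $|g_{\alpha,n}|\leq(C|z|)^{|n|}$ by \eqref{HL}. We look for $2\pi i$-periodic functions
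\[
v_\pm(y)=1+\sum_\alpha\sum_{\pm n\geq1}\frac{b_{\alpha,n}}{e^{y-y_{\alpha,n}}-1}
\]
such that
\begin{equation}\label{vsystem}
b_{\alpha,n}=\zeta_\alpha^{\mp1}g_{\alpha,n}v_\mp(y_{\alpha,n})\quad(\pm n\geq1),\qquad\text{where}\quad\zeta_\alpha=\frac{v_-(y_{\alpha,0})}{v_+(y_{\alpha,0})}.
\end{equation}
With respect to the norm $\sum2^{|n|}|b_{\alpha,n}|$, the evaluations in \eqref{vsystem} are affine functionals of norm $O((1+|n|)^\nu)$. Thus \eqref{vsystem} is a contraction near $b=0$ when $z$ is small. Its solution is holomorphic in $z$ and in a complex neighbourhood of $a$. The Taylor coefficients in $z$ are determined recursively by \eqref{vsystem}. They are rational in $e^y$, $e^{a_\alpha/2}$ and $q^{1/2}$, and the coefficient of $z^k$ has poles only at points with $|n|\leq k$.

\begin{proposition}[First pair of solutions]\label{firstprop}
The admissible functions $\Psi_\pm=\psi_\pm v_\pm$ have the following properties.
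\begin{enumerate}
\item[(i)] Let $p=y_{\alpha,n,r}$ with $\pm r>0$. Then $\Psi_\pm$ and $\Psi_\mp-c_p(y-p)^{-1}\Psi_\pm$ are regular at $p$, where
\begin{equation}\label{cp}
c_p=\zeta_\alpha^{\pm1}\Res_{y=a_\alpha+2\pi ir}\varrho^{\pm1}
\end{equation}
does not depend on $n$.
\item[(ii)] We have $\{\Psi_+,\Psi_-\}=1$, and $\Psi_\pm$ solve \eqref{baxter} for a function $t$ of the form \eqref{curve} whose coefficients differ from those of $t_0$ by $O(z)$.
\item[(iii)] The map $a\mapsto\mu=\log\kappa$ is a local inverse of the quantum mirror map.
\item[(iv)] We have $\sum_\alpha\delta a_\alpha\log\zeta_\alpha=-\delta W$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) For $\pm r>0$, the zeros of $\psi_\pm$ cancel the poles of $v_\pm$, and $\Psi_\mp$ has at most a simple pole. For $n=0$, the formula for its residue is the definition of $\zeta_\alpha$. For $n\neq0$, it is the first equation in \eqref{vsystem}, because $\varrho(y+i\h n)/\varrho(y)$ is $2\pi i$-periodic.

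(ii) The function
\begin{equation}\label{wronsk}
\{\Psi_+,\Psi_-\}=v_+(y+i\h)v_-(y)-z\Theta(y)v_+(y)v_-(y+i\h)
\end{equation}
is regular everywhere by (i). It is also periodic and bounded, and it tends to $1$ as $\re y\to+\infty$. So it equals $1$, and in particular $v_+v_-\to1$ as $\re y\to-\infty$. It follows that \eqref{baxter} holds with
\[
t(y)=\Lambda^2\big(\Psi_+(y+i\h)\Psi_-(y-i\h)-\Psi_+(y-i\h)\Psi_-(y+i\h)\big).
\]
By (i), $t$ is entire. The ratio $t/t_0$ is periodic, tends to $1$ at both ends, and equals $1$ at $z=0$. This gives the form \eqref{curve}.

(iii) The function $X=\Lambda\Psi_+(y+i\h)/\Psi_+(y)=t_0(y)v_+(y+i\h)/v_+(y)$ solves \eqref{riccati}. On the line $\re y=y_j$ we have $v_+=1+O(z)$, so $X$ is the solution used in \eqref{mirror}, and $v_+$ does not contribute to the integral. The mean of $\log(t_0e^{-(N/2-j)y})$ on this line is $a_1+\dots+a_j$.

(iv) It suffices to prove the identity coefficientwise in $z$. By rationality, we may work in the setting of Lemma \ref{NSlemma}, with $i\h$ replaced by $\ve_1$. There $\log v_+(y+\ve_1)$ contains only modes $e^{ky}$ with $k\geq0$, and $\log v_-(y)$ only modes with $k<0$. Since \eqref{wronsk} equals $1$, their sum is the solution $\rho$ of \eqref{TBA}. Moreover,
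\[
\partial_{a_\alpha}\log\Theta=\sum_{k\geq1}\big(e^{-k(y-y_{\alpha,-1})}-e^{k(y-y_{\alpha,0})}\big).
\]
Hence the mean of $\rho\,\partial_{a_\alpha}\log\Theta$ is $-\log\zeta_\alpha-\log v_+(-\infty)$. The last term drops out because $\sum\delta a_\alpha=0$.
\end{proof}

\subsection{Second pair of solutions}
We now remove the poles of $\Psi=(\Psi_+,\Psi_-)$. Let $P_\pm=\{y_{\alpha,0,r}:\pm r>0\}$ and $P=P_+\cup P_-$. By \eqref{HL} and \eqref{rhoshift}, $|c_p|\leq(C\tilde z)^{|r|}$. Let $\mathsf k(y)=\frac{2\pi}\h(e^{2\pi y/\h}-1)^{-1}$ and consider the linear system
\begin{equation}\label{usystem}
u_\pm(y)=u^0_\pm(y)-\sum_{p\in P_\pm}c_pu_\mp(p)\mathsf k(y-p).
\end{equation}
For small $\tilde z$, it is a contraction for the coefficients $c_pu_\mp(p)$ in $\ell^1$ with weight $2^{|r|}$. Let $Y(y)$ be the matrix whose columns are the solutions $(u_+,u_-)^T$ with $u^0=(1,0)^T$ and $u^0=(0,1)^T$. It is admissible and $i\h$-periodic.

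For $p\in\mathcal P$, put $f_p=c_p/(y-p)$ and $U_p=1+f_p\mathsf e_p$, where $\mathsf e_p$ is the matrix unit $E_{12}$ if $r>0$ and $E_{21}$ if $r<0$. Then $U_pY$ is regular at $p$ by \eqref{usystem}, and $\Psi U_p^{-1}$ is regular at $p$ by Proposition \ref{firstprop}. Liouville's theorem gives $\det Y=1$. Together with \eqref{Sasymp}, this proves the following.

\begin{proposition}[Second pair of solutions]\label{secondprop}
The components of $\Phi=(\varphi_1,\varphi_2)=\Psi Y$ are entire solutions of \eqref{baxter} with $\{\varphi_1,\varphi_2\}=1$. They satisfy
\[
|\varphi_j(x+i\eta)|\leq Ce^{\frac N2(|\eta|/\h-\frac12)|x|},\qquad x\in\R,\quad|\eta|\leq\h .
\]
\end{proposition}

Let $\tau=\det(1+L)$ be the determinant of the system \eqref{usystem}. Here $L_{pp'}=\mathsf k(p-p')c_{p'}$ if $p$ and $p'$ lie in different halves of $P$, and $L_{pp'}=0$ otherwise. After a diagonal conjugation, the entries of $L$ are absolutely summable with small sum, so $\tau\neq0$. Expanding in principal minors and using Cauchy's determinant, we obtain the absolutely convergent series
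\begin{equation}\label{tausum}
\tau=\sum_{\substack{I\subset P\text{ finite}\\|I\cap P_+|=|I\cap P_-|}}\mathsf w(I),\qquad\mathsf w(I)=\prod_{p\in I}\frac{2\pi c_p}\h\prod_{\{p,p'\}\subset I}\langle p-p'\rangle^{2\operatorname{sgn}(rr')}.
\end{equation}

\begin{lemma}\label{varlemma}
Let $\Gamma=Y'Y^{-1}$ and $m_p=\Res_p\big(\delta f_p\tr(\mathsf e_p\Gamma)\big)$. Then $\delta\log\tau=\sum_{p\in P}m_p$.
\end{lemma}
\begin{proof}
Regard the weights $c_p$ and the positions $p$ as independent variables. By symmetry, it is enough to vary those with $p\in P_+$. We have $\tau=\det(1-\mathsf M)$, where
\[
\mathsf M_{xx'}=\sum_{p\in P_+}\mathsf k(x-p)c_p\mathsf k(p-x')c_{x'},\qquad x,x'\in P_- .
\]
Hence $\partial_{c_p}\log\tau=g(p)$ and $\partial_p\log\tau=c_pg'(p)$, where
\[
g(y)=-\sum_{x,x'\in P_-}\mathsf k(y-x)c_x(1-\mathsf M)^{-1}_{xx'}\mathsf k(x'-y).
\]
Since $\delta f_p=\delta c_p(y-p)^{-1}+c_p\,\delta p\,(y-p)^{-2}$, it remains to show that $g=\Gamma_{21}$.

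Fix $y_0$ off the lines $\re y=a_\alpha$, and let $u$ solve \eqref{usystem} with $u^0=(\mathsf k(y-y_0),0)^T$. Then $g(y_0)=u_-(y_0)$. The vector $Y^{-1}u$ is $i\h$-periodic, regular on $\mathcal P$, bounded at $-\infty$, and zero at $+\infty$. By Liouville's theorem,
\[
u(y)=\mathsf k(y-y_0)Y(y)Y(y_0)^{-1}(1,0)^T .
\]
Letting $y\to y_0$ in the second component gives $g(y_0)=\Gamma_{21}(y_0)$.
\end{proof}

\section{From the entire solutions to the spectral determinant}\label{tracesec}

In this section, we compute $\delta\log\Xi$, where $\kappa=\kappa(a)$ is given by Proposition \ref{firstprop}. The result is Theorem \ref{tracethm}, and its proof requires three lemmas. We write $\Wr(f,g)=f'g-fg'$.

\subsection{The resolvent}
\begin{lemma}\label{reslemma}
We have $\displaystyle\delta\log\Xi=\frac i{2\pi}\int_\R\delta t\,\Wr(\Phi)\,dy$.
\end{lemma}
\begin{proof}
Since $\re\kappa_j>0$, the form of $H$ is coercive on $\mathcal H$, so $H$ is invertible. We claim that $H^{-1}$ has the kernel
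\[
\mathsf R(y,y')=\frac i{2\h}\,\frac{\varphi_1(y)\varphi_2(y')-\varphi_2(y)\varphi_1(y')}{\sinh(\pi(y-y')/\h)}.
\]
Let $f\in C_c^\infty(\R)$ and $u=\int\mathsf R(\cdot,y')f(y')dy'$. Then $u$ is holomorphic for $|\im y|<\h$ and continuous up to the boundary. It obeys the bound of Proposition \ref{secondprop} with an extra factor $e^{-\pi|x|/\h}$. By the Paley--Wiener theorem, $u\in\mathcal H$.

The numerator of $\mathsf R$ equals $\pm1/\Lambda$ at $y=y'\pm i\h$, and the denominator changes sign under these shifts. The Plemelj formula and \eqref{baxter} therefore give
\[
\Lambda\big(u(y+i\h)+u(y-i\h)\big)+t(y)u(y)=f(y),\qquad y\in\R .
\]
Pair this equation with $e^{-\ve y^2}g$, where $g\in\mathcal H$, and shift the contours in the first two terms by $\mp i\h/2$. Since $e^{-\ve y^2}g\to g$ in $\mathcal H$ as $\ve\downarrow0$, we obtain $Hu=f$ in the form sense. This proves the claim.

Finally, $\partial_{\kappa_j}\log\Xi$ is the trace of $e^{(N/4-j/2)y}H^{-1}e^{(N/4-j/2)y}$. This trace class operator has a continuous kernel, and $\mathsf R(y,y)=\frac i{2\pi}\Wr(\Phi)$.
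\end{proof}

\subsection{Reduction to a Barnes integral}
For an admissible function $F$, define
\begin{equation}\label{barnes}
\int_{\mathsf C}F=\int_\R F\,dy+2\pi i\sum_{r>0,\ \im p<0}\Res_pF-2\pi i\sum_{r<0,\ \im p>0}\Res_pF .
\end{equation}
If $F$ is meromorphic and only finitely many of its poles occur in the sums, this is an integral along a contour which passes below the poles with $r>0$ and above those with $r<0$.

Let $\ell=\log\varrho$ and $G=\delta t\,\Psi_+\Psi_-=\delta t\,v_+v_-/t_0$. For a derivation $D$, put
\begin{equation}\label{FD}
F_D:=\delta t\,(\Psi_+D\Psi_--\Psi_-D\Psi_+)=G\,D\ell+P_D,\qquad P_D:=\frac{\delta t}{t_0}(v_+Dv_--v_-Dv_+).
\end{equation}
Thus $\delta t\Wr(\Psi)=-F_\partial$, where $\partial=\partial_y$. The functions $G$ and $P_\partial$ are $2\pi i$-periodic and decay exponentially as $\re y\to\pm\infty$. At the points occurring in \eqref{barnes}, we have $|r|\leq\h|n|/2\pi$, and $\ell'$ is regular and polynomially bounded by \eqref{rhoshift}. Hence \eqref{barnes} converges absolutely for $F=F_\partial$.

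\begin{lemma}\label{redlemma}
We have $\displaystyle\frac i{2\pi}\int_\R\delta t\,\Wr(\Phi)\,dy=\delta\log\tau-\frac i{2\pi}\int_{\mathsf C}F_\partial$.
\end{lemma}
\begin{proof}
Let $M$ be the unimodular matrix with rows $\Lambda\Psi(y+i\h)$ and $\Psi(y)$, and put
\[
B=M^{-1}\delta M=\begin{pmatrix}\{\delta\Psi_+,\Psi_-\}&\{\delta\Psi_-,\Psi_-\}\\-\{\delta\Psi_+,\Psi_+\}&-\{\delta\Psi_-,\Psi_+\}\end{pmatrix}.
\]
Applying $\delta$ to \eqref{baxter} gives
\begin{equation}\label{telescope}
B(y)-B(y-i\h)=\delta t\,(\Psi_-,-\Psi_+)^T\Psi .
\end{equation}
Since $\det Y=1$, we have $\Wr(\Phi)=\Wr(\Psi)+\Psi\Gamma(\Psi_-,-\Psi_+)^T$. As $\Gamma$ is $i\h$-periodic, it follows that
\begin{equation}\label{Keq}
\delta t\Wr(\Phi)=-F_\partial+K(y)-K(y-i\h),\qquad K=\tr(\Gamma B).
\end{equation}

The entries $B_{21}$ and $B_{12}$ equal $\varrho(y)^{-1}$ and $\varrho(y+i\h)$, respectively, times $2\pi i$-periodic admissible functions which are bounded at $\pm\infty$. By \eqref{Sasymp}, $B=O(|y|)$ at the ends of the strip $-\h\leq\im y\leq0$, while $\Gamma$ decays exponentially. Hence
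\[
\frac i{2\pi}\int_\R\big(K(y)-K(y-i\h)\big)dy=\sum_{-\h<\im p<0}\Res_pK .
\]
Near $p$, write $M=M_0U_p$ and $Y=U_p^{-1}Y_0$ with $M_0$ and $Y_0$ regular. Then
\[
K=\tr(Y_0'Y_0^{-1}M_0^{-1}\delta M_0)+\delta f_p\tr(\mathsf e_p\Gamma)-f_p'\tr(\mathsf e_pB),
\]
and all three traces are regular at $p$. So $\Res_pK=m_p+e_p$, where $e_p=c_p(\tr\mathsf e_pB)'(p)$. The number $m_p$ depends only on $p$ modulo $i\h$, and the strip contains one point of each class. By Lemma \ref{varlemma}, the terms $m_p$ add up to $\delta\log\tau$.

The left-hand side of \eqref{Keq} is entire, so $\Res_pF_\partial=e_p-e_{p-i\h}$. If $\pm r>0$, then $\varrho^{\mp1}$ and its derivative are $O((Cz)^k)$ at $p\mp i\h k$, by \eqref{HL} and \eqref{rhoshift}. Hence $e_{p\mp i\h k}\to0$ as $k\to+\infty$. Summing, we find
\[
e_p=\sum_{k\geq0}\Res_{p-i\h k}F_\partial\quad(r>0),\qquad e_p=-\sum_{k\geq1}\Res_{p+i\h k}F_\partial\quad(r<0).
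\]
As $p$ runs over the strip, these are exactly the residue terms in $-\frac i{2\pi}\int_{\mathsf C}F_\partial$.
\end{proof}

\subsection{Evaluation of the Barnes integral}
The next lemma explains why the Euler operator, and in particular a derivative in $\h$, appears in \eqref{Jdef}. Let $G_0=\delta\log t_0$.

\begin{lemma}\label{barneslemma}
We have $\displaystyle\int_{\mathsf C}F_\partial=\int_\R G_0\ell'\,dy-\delta(E-1)W$.
\end{lemma}
\begin{proof}
The functions $G$ and $P_\partial$ are holomorphic in $z$, and the convergence of \eqref{barnes} is uniform for small complex $z$. The function $\ell'$ depends on $\xi$ only through the constant $i\xi/\h$. We may therefore argue coefficientwise in $z$, letting $E$ act on $z^k$ as multiplication by $-k\xi$. The coefficients of $G$ and $P_\partial$ have finitely many poles modulo $2\pi i$ and are meromorphic in $\h$. Thus $\mathsf C$ becomes an ordinary contour, and we may differentiate in $\h$.

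Let $\cE=(y-i\pi)\partial_y+E$. This derivation commutes with the shift $y\mapsto y+i\h$ and satisfies $\cE(y-y_{\alpha,n})=y-y_{\alpha,n}$. Let $\Sigma(f)$ be the sum of the residues of $f$ at the points $y_{\alpha,n}$, which are the points between $\mathsf C$ and $\mathsf C+2\pi i$. Suppose that $f$ is rational in $e^y$ with poles in $\mathcal P$, vanishes at $+\infty$, and has a finite limit $f_-$ at $-\infty$. The residue theorem, applied to $f$ and to $(y-i\pi)f$, gives
\begin{equation}\label{periodic}
\Sigma(f)=-f_-,\qquad\int_{\mathsf C_x}f=xf_--\Sigma\big((y-i\pi)f\big)+o(1),\qquad x\to+\infty,
\end{equation}
where $\mathsf C_x$ is the part of $\mathsf C$ starting at $-x$. Since $P_\partial$ and $P_E$ vanish at both ends, we obtain
\begin{equation}\label{step1}
\int_{\mathsf C}P_\partial=-\Sigma(P_\cE).
\end{equation}

Next, since \eqref{wronsk} equals $1$, we have $B_{11}=\delta\log\psi_+(y+i\h)+h(y)$, where
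\[
h(y)=\delta v_+(y+i\h)v_-(y)+z\Theta(y)\big(G_0(y)v_+(y)-\delta v_+(y)\big)v_-(y+i\h).
\]
So \eqref{telescope} gives $G-G_0=h(y)-h(y-i\h)$. The function $h$ vanishes at $+\infty$ and has a limit $h_-$ at $-\infty$. At $-\infty$, we have $\ell'=i(\xi-Ny)/\h$ and $\log z\Theta=-\xi+Ny+iN\h/2$, up to exponentially small terms. Shifting the contour by $i\h$ and using \eqref{periodic} twice, we find
\begin{align*}
\int_{\mathsf C_x}(G-G_0)\ell'&=-\int_{\mathsf C_x}h\,(\log\Theta)'+h_-\big(\xi+Nx-\tfrac{iN\h}2\big)+o(1)\\
&=\Sigma\big((y-i\pi)h\,(\log\Theta)'\big)+\Sigma\big(h\,E\log z\Theta\big)+o(1).
\end{align*}
The limit is $\Sigma(h\,\cE\log z\Theta)$. The function $\cE\ell$ is regular at all $y_{\alpha,n}$, and $\cE\log z\Theta=(\cE\ell)(y+i\h)-(\cE\ell)(y)$. Summation by parts in $n$ now gives
\begin{equation}\label{step2}
\int_{\mathsf C}(G-G_0)\ell'=-\Sigma\big((G-G_0)\cE\ell\big).
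\end{equation}
Adding \eqref{step1} and \eqref{step2}, we arrive at
\begin{equation}\label{step3}
\int_{\mathsf C}F_\partial=\int_\R G_0\ell'\,dy-\Sigma(F_\cE)+\Sigma(G_0\,\cE\ell).
\end{equation}

It remains to compute the residues. At $p=y_{\alpha,n}$, the functions $\Psi_+$ and $\Psi_--f_p\Psi_+$ are regular. This is a restatement of \eqref{vsystem}, so it holds coefficientwise for all nearby $\h$ and may be differentiated. Hence the principal part of $F_\cE$ is that of $\delta t\,\Psi_+^2\cE f_p$. Since $\cE f_p=(E\log c_p-1)f_p$, we get
\[
\Res_pF_\cE=(E\log c_p-1)\Res_pG .
\]
The factor $c_p$ does not depend on $n$, and $\sum_n\Res_{y_{\alpha,n}}G=\Res_{y_{\alpha,0}}G_0=-\delta a_\alpha$. By \eqref{cp}, the value of $\cE\ell$ at $y_{\alpha,0}$ is $E\log(c_p/\zeta_\alpha)-1$. The last two terms of \eqref{step3} therefore add up to $\sum_\alpha\delta a_\alpha E\log\zeta_\alpha$. By Proposition \ref{firstprop}(iv), this equals $-E\delta W=-\delta(E-1)W$.
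\end{proof}

Combining Lemmas \ref{reslemma}--\ref{barneslemma} with \eqref{oneloop}, we obtain the main result of this section.

\begin{theorem}[Trace formula]\label{tracethm}
Under Assumption \ref{small},
\[
\delta\log\Xi=\delta\Big(J_0+\frac i{2\pi}(E-1)W+\log\tau\Big).
\]
\end{theorem}

\section{From the trace formula to the grand potential}\label{sumsec}

In this section, we identify the series \eqref{tausum} with the sum over $n$ in \eqref{conj}, and then remove the restrictions on the parameters.

\begin{lemma}\label{sumlemma}
Under Assumption \ref{small}, we have $e^{J_0+\frac i{2\pi}(E-1)W}\tau=\Xi^{\rm TS}$.
\end{lemma}
\begin{proof}
For a finite set $I\subset P$, let $n_\alpha$ be the number of its points on the line $\re y=a_\alpha$ with $r>0$, minus the number with $r<0$. We call $n$ the charge of $I$. Then $\mathsf w(I)=\mathsf w^0_a(I)\prod\zeta_\alpha^{n_\alpha}$, where $\mathsf w^0_a$ is the weight with all $\zeta_\alpha$ replaced by $1$. Let $\hat c_p=\mathsf w^0_a(\{p\})$. These explicit weights are defined for all $a\in\C^N$ with decreasing real parts.

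Since $W$ is $2\pi i\mathsf Q$-periodic, Proposition \ref{firstprop}(iv) shows that the shift $a\mapsto a+2\pi in$ increases $\frac i{2\pi}(E-1)W$ by $\sum n_\alpha\log\zeta_\alpha$. So it is enough to prove that
\begin{equation}\label{sector}
\sum_{I\text{ of charge }n}\mathsf w^0_a(I)=e^{J_0(a+2\pi in)-J_0(a)}\,Z\Big(\frac{4\pi^2i}\h,-\frac{4\pi^2i}\h,\frac{2\pi(a+2\pi in)}\h;(-1)^N\tilde z\Big),\qquad n\in\mathsf Q .
\end{equation}

We first treat $n=0$. Such sets $I$ are the Frobenius coordinates of $N$-tuples of partitions: on the line $\re y=a_\alpha$, the values of $r$ are $\lambda^\alpha_k-k+\frac12$ and $k-(\lambda^\alpha)'_k-\frac12$, for $(k,k)\in\lambda^\alpha$. For $r,r'>0$, equation \eqref{rhoshift} gives
\begin{equation}\label{hook}
\hat c_{a_\alpha+2\pi ir}\,\hat c_{a_\alpha-2\pi ir'}=\tilde z^{\,r+r'}\prod_{\substack{k\in\Z\\-r'<k<r}}\prod_\beta\langle a_{\alpha\beta}+2\pi ik\rangle^{-2},
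\end{equation}
where the vanishing factor is omitted. Introduce the characters
\[
\mathcal U=\sum_\alpha e^{2\pi a_\alpha/\h},\qquad\mathcal B=\sum_\alpha\sum_{(k,j)\in\lambda^\alpha}e^{2\pi a_\alpha/\h}\tilde q^{\,j-k},\qquad\mathcal I=\sum_{p\in I}\operatorname{sgn}(r)e^{2\pi p/\h}=(\tilde q^{1/2}-\tilde q^{-1/2})\mathcal B .
\]
By the formula for the tangent character \cite[Theorem 2.11 and its proof]{NY1}, the weights in \eqref{Zdef} satisfy
\[
\sum(e^x+e^{-x})=\mathcal U^*\mathcal B+\mathcal B^*\mathcal U-\mathcal I\mathcal I^*,
\]
where $*$ inverts all monomials. Apply the multiplicative map $e^x+e^{-x}\mapsto[x]^{-2}$. The constant monomials on the right cancel. By \eqref{hook}, the first two terms give $\tilde z^{-|\lambda|}\prod_{p\in I}\hat c_p$, and the last term gives the product over pairs in \eqref{tausum}. Thus $\mathsf w^0_a(I)=\tilde z^{|\lambda|}\prod[x]^{-2}$. Since $[x][-x]=-[x]^2$ and there are $N|\lambda|$ factors, this proves \eqref{sector} for $n=0$.

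For general $n$, describe $I$ by the symmetric difference $I\triangle P_-$. The shift $a_\alpha\mapsto a_\alpha+2\pi i$ preserves $P$ and moves $p_0=a_\alpha+i\pi$ from $P_+$ to $P_-$. It multiplies $\varrho$ by $\langle y-p_0\rangle^2$. Hence it inverts $\hat c_{p_0}$ and multiplies every other $\hat c_p$ by $\langle p-p_0\rangle^{2\operatorname{sgn}r}$. At fixed $I\triangle P_-$, the shift therefore lowers $n_\alpha$ by one and divides the weight by $\hat c_{p_0}$. On the other hand, by \eqref{J0def} and \eqref{jshift}, it multiplies $e^{J_0}$ by
\[
e^{i\xi(a_\alpha+i\pi)/\h}\prod_{\beta\neq\alpha}\mathsf D(a_{\alpha\beta}).
\]
This equals $\hat c_{p_0}$ up to a factor which depends only on $\h$, and that factor cancels when $\sum n_\alpha=0$. So \eqref{sector} reduces to the case $n=0$.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}[The Codesido--Grassi--Mari\~no formula for $Y^{N,0}$]\label{mainthm}
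Let $N\geq2$, $\h>0$ and $\xi\in\R$. Let $\Xi$ be the determinant \eqref{Xidef}, $a(\mu)$ the quantum mirror map \eqref{mirror}, and $J$ the grand potential \eqref{Jdef}, extended to all $\h$ by Theorem \ref{convthm}. There are $R>0$ and a constant $A=A(\xi,\h)$ such that
\[
\Xi(e^{\mu_1},\dots,e^{\mu_{N-1}})=\sum_{n\in\Z^{N-1}}\exp\Big(A+J\big(a(\mu+2\pi in)\big)\Big),\qquad\mu\in\mathcal D_R .
\]
\end{theorem}
\begin{proof}
Choose $\xi_0<\xi$ and a compact interval $I$ with $\h$ in its interior. For large $R$, the function $\Xi^{\rm TS}(a(\mu))$ is defined on $\mathcal D_R\times(\xi_0,\infty)\times I$. We claim that
\begin{equation}\label{cross}
\Xi(e^\mu)\,\Xi^{\rm TS}(a(\mu'))=\Xi(e^{\mu'})\,\Xi^{\rm TS}(a(\mu)),\qquad\mu,\mu'\in\mathcal D_R,
\end{equation}
throughout this set.

Suppose first that Assumption \ref{dioph} holds and that $\xi$ is large. By Theorem \ref{tracethm} and Lemma \ref{sumlemma}, the ratio $\Xi/\Xi^{\rm TS}$ is constant for $a$ in a real open set. By Proposition \ref{firstprop}(iii), $a$ is a local holomorphic coordinate on the convex domain $\mathcal D_R$. This proves \eqref{cross} for large $\xi$. Both sides are real-analytic in $\xi$, so \eqref{cross} holds for all $\xi>\xi_0$.

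An arbitrary $\h$ is the limit of an increasing sequence of values satisfying Assumption \ref{dioph}. By Lemma \ref{Xilemma} and Theorem \ref{convthm}, equation \eqref{cross} passes to the limit. Neither $\Xi$ nor $\Xi^{\rm TS}$ vanishes identically, so their ratio is a nonzero constant $e^A$.
\end{proof}

\begin{remark}
The theorem shows that the sum \eqref{XiTS} continues to an entire function of $\kappa_1,\dots,\kappa_{N-1}$, as predicted in \cite{CGM}. The constant $e^A$ is then fixed by $\Xi(0)=1$. The zero set of this entire function is exactly the set of $\kappa$ for which $H$ has a nonzero null vector in $\mathcal H$. This is the exact quantization condition of \cite{CGM}.
\end{remark}

\section{Conclusions and perspectives}\label{conclsec}

We have proved formula \eqref{conj} for the mirror curves of $Y^{N,0}$ in every genus, for all positive values of the mass and of $\h$. The conjecture for a general toric threefold remains open, and we have not evaluated the constant $A$ in closed form.

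Sections \ref{solsec}--\ref{sumsec} rely mainly on the fact that the curve is quadratic in $e^{\mathsf p}$. We expect them to extend to nonzero Chern--Simons levels and to theories with fundamental matter. Passing from Diophantine to arbitrary $\h$ would then require the corresponding blowup equations. It would also be interesting to use the solutions of Proposition \ref{secondprop} to locate the joint spectrum of the relativistic Toda lattice inside the zero set of $\Xi$.

\appendix

\section{The double sine function}\label{appA}

Let $S(y)=s_b(y/2\pi b)$, where $\h=2\pi b^2$ and $s_b$ is the function used in \cite{LR}. Thus
\begin{equation}\label{Sdef}
\log S(y)=i\int_0^\infty\frac{ds}s\Big(\frac{\sin sy}{2\sinh\pi s\,\sinh\frac{\h s}2}-\frac y{\pi\h s}\Big),\qquad|\im y|<\pi+\frac\h2 .
\end{equation}
The following properties can be found in \cite[Appendix A]{R}. The function $S$ is meromorphic, with zeros at $i\h(m+\frac12)+2\pi i(l+\frac12)$, $m,l\geq0$, and poles at the opposite points. It satisfies
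\begin{equation}\label{Sshift}
\frac{S(y+\frac{i\h}2)}{S(y-\frac{i\h}2)}=2\cosh\frac y2,\qquad\frac{S(y+i\pi)}{S(y-i\pi)}=2\cosh\frac{\pi y}\h,\qquad S(y)S(-y)=1 .
\end{equation}
Uniformly in horizontal strips,
\begin{equation}\label{Sasymp}
\pm\log S(y)=-\frac{iy^2}{4\h}-\frac{i\pi^2}{12\h}-\frac{i\h}{48}+O(e^{-c|\re y|}),\qquad\re y\to\pm\infty .
\end{equation}

\begin{lemma}
Let $\mathsf D(x)^{-1}=S(x+i\pi+\frac{i\h}2)S(x+i\pi-\frac{i\h}2)$. Then
\begin{equation}\label{jshift}
e^{\mathsf j(x\pm2\pi i)-\mathsf j(x)}=\mathsf D(\pm x),\qquad\re x>0 .
\end{equation}
Moreover, in the notation of Section \ref{tracesec},
\begin{equation}\label{oneloop}
-\frac i{2\pi}\int_\R G_0\ell'\,dy=\delta J_0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal R[f]$ denote $\frac1{2\pi i}\oint f\,ds$ along the contour of \eqref{chidef}, plus half the residue of $f$ at $s=0$. Closing the contour in \eqref{Sdef} in the upper half-plane gives the first of the formulas
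\[
\log S(y)=-\frac{i\pi}2\,\mathcal R\Big[\frac{e^{-sy}}{s\sin\pi s\,\sin\frac{\h s}2}\Big],\qquad\mathsf j(x)=-\frac\pi2\,\mathcal R\Big[\frac{e^{-sx}\cot\frac{\h s}2}{s\sin^2\pi s}\Big].
\]
The second is \eqref{J0def}, the polynomial being the contribution of $s=0$. Both hold in the right half-plane. The identity $e^{-2\pi is}-1=-2ie^{-i\pi s}\sin\pi s$ now gives \eqref{jshift} with the upper sign. The lower sign follows from $\mathsf D(x-2\pi i)\mathsf D(-x)=1$.

By \eqref{Sdef},
\[
\ell'(y)=\frac{i\xi}\h-i\sum_\beta\int_0^\infty\Big(\frac{\cos(s(y-a_\beta))\coth\frac{\h s}2}{\sinh\pi s}-\frac2{\pi\h s^2}\Big)ds .
\]
Also, $G_0=-\frac12\sum_\alpha\delta a_\alpha\tanh\frac{y-a_\alpha}2$ decays exponentially, and
\[
\int_\R G_0(y)\cos(s(y-a_\beta))\,dy=\sum_\alpha\delta a_\alpha\frac{\pi\sin sa_{\alpha\beta}}{\sinh\pi s}.
\]
So the left-hand side of \eqref{oneloop} equals
\[
\frac\xi{2\pi\h}\sum_\alpha a_\alpha\delta a_\alpha-\frac12\sum_{\alpha<\beta}\delta a_{\alpha\beta}\int_0^\infty\Big(\frac{\sin(sa_{\alpha\beta})\coth\frac{\h s}2}{\sinh^2\pi s}-\frac{2a_{\alpha\beta}}{\pi^2\h s^2}\Big)ds .
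\]
Closing the contour as before shows that the last integral is $-2\mathsf j'(a_{\alpha\beta})$.
\end{proof}

\section{The Nekrasov--Shatashvili limit}\label{appB}

The following result is due to \cite{NS,MY,Bou}. We include a proof at the level of formal power series. Replace $i\h$ by $\ve_1$ in $\Theta$ and $W$, where $\re\ve_1>0$, and let the numbers $|\re a_\alpha|$ be small compared with $\re\ve_1$. Let $\oint$ denote the mean over the circle $\re y=-\frac12\re\ve_1$ in $\C/2\pi i\Z$. Let $\mathsf U$ be the operator which multiplies $e^{ky}$ by $e^{-|k|\ve_1}$.

\begin{lemma}\label{NSlemma}
The limit defining $W$ exists coefficientwise in $z$, and $\delta W=\oint\rho\,\delta\log\Theta$, where $\rho$ is the unique power series in $z$ without constant term such that
\begin{equation}\label{TBA}
e^\rho=1+z\Theta\,e^{\mathsf U\rho}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\ve_2>0$, $\ve=\ve_1+\ve_2$, and $y_{jk}=y_j-y_k$. The contour integral representation of \eqref{Zdef}, see \cite{FM} for a proof, states that the coefficient of $z^n$ is
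\[
\frac1{n!}\Big(\frac{[\ve]}{[\ve_1][\ve_2]}\Big)^n\oint\cdots\oint\prod_{j=1}^n\frac1{t_0(y_j-\ve_2)t_0(y_j+\ve_1)}\prod_{j\neq k}\frac{[y_{jk}][y_{jk}+\ve]}{[y_{jk}+\ve_1][y_{jk}+\ve_2]}.
\]
By Cauchy's determinant, this equals
\[
\frac1{n!}\oint\cdots\oint\prod_jf(y_j)\,\det\Big(\frac1{[y_{jk}+\ve_2]}\Big)\prod_{j<k}\big(1+\ve_2U(y_{jk})\big).
\]
Here $f$ and $U$ are analytic near the contour and near $\ve_2=0$, where they reduce to $\Theta$ and to the kernel $\sum_ke^{-|k|\ve_1}e^{ky}$ of $\mathsf U$.

Expand the determinant into cycles and the last product into edges. Then $\log Z$ is the sum over connected diagrams. For analytic periodic functions $f_1,\dots,f_l$, and with $y_{l+1}=y_1$,
\[
\oint\cdots\oint\prod_{j=1}^l\frac{f_j(y_j)}{[y_j-y_{j+1}+\ve_2]}=\frac1{l\ve_2}\oint f_1\cdots f_l+O(1),\qquad\ve_2\downarrow0 .
\]
Indeed, for $f_j=e^{k_jy}$ the integral vanishes unless $\sum k_j=0$, and then it equals $e^{-m\ve_2}/[l\ve_2]$ with $0\leq m\leq l\sum|k_j|$. Thus each cycle contributes a factor $O(\ve_2^{-1})$ and each edge a factor $\ve_2$. So $\ve_2\log Z$ has a limit, and only the diagrams in which the cycles are joined into a tree contribute to it. By rationality, the limit exists for all generic $\ve_1$ and $a$.

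In the resulting sum over trees, a cycle of length $l$ is a vertex of weight $(-1)^{l-1}(z\Theta)^l/l^2$, and an edge between cycles of lengths $l$ and $l'$ has weight $ll'U$. Varying $\log\Theta$ marks a vertex and multiplies its weight by $l$. Hence $\delta W=\oint\rho\,\delta\log\Theta$, where the sum $\rho$ over rooted trees satisfies
\[
\rho=\sum_{l\geq1}\frac{(-1)^{l-1}}l(z\Theta)^le^{l\mathsf U\rho}.
\]
This is \eqref{TBA}.
\end{proof}

\end{document}
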